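\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cL}{\mathcal L}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Truncated loops and open subsets of cubic fourfolds]{Truncated loops and the absence of group actions on open subsets of cubic fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational cubic fourfold has many birational actions of the additive and of the multiplicative group. We use a parity property of cycles on spaces of truncated loops to prove that none of them is regular on an open subset: no smooth cubic fourfold contains an open set of the form $Z\times\A^1$ or $Z\times\Gm$. The same property shows that a weighted homogeneous isolated hypersurface singularity of dimension at least two admits an additive group action if and only if its Hessian has rank at least two.
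\end{abstract}

\maketitle

\section*{Introduction}

How close a smooth cubic $X\subset\p^5$ can be to projective space is a question going back to Morin and Fano. The cubics in the Hassett divisor $\mathcal C_{14}$ are rational, and Russo and Staglian\`o proved the same for $\mathcal C_{26}$, $\mathcal C_{38}$ and $\mathcal C_{42}$ by constructing congruences of multisecant curves, see \cite{RS,RS42}. In the opposite direction, the very general cubic fourfold is irrational by \cite{KKPY}, and a rational one has an associated K3 surface by \cite{Guere}. According to the preprint \cite{OAI}, the converse of the last statement fails.

Once $X$ is known to be rational, one may ask how large an open set it shares with $\p^4$, or with any ruled variety. An open subset isomorphic to $Z\times\A^1$ is called a {\it cylinder}. Quadrics, intersections of two quadrics of dimension at least two, and all smooth projective rational surfaces contain cylinders. The survey \cite{CPPZ} raises the question for rational cubic hypersurfaces, about which obstructions to rationality can say nothing. We answer it for fourfolds, together with its multiplicative analogue. All varieties are defined over $\C$.

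\begin{thmA}
Let $X\subset\p^5$ be a smooth cubic fourfold. No nonempty open subset of $X$ is isomorphic to $Z\times\A^1$ or to $Z\times\Gm$ for a variety $Z$. Equivalently, every regular action of a connected linear algebraic group on an open subset of $X$ is trivial.
\end{thmA}

Thus the group $\operatorname{PGL}_5$ acts birationally on each of the cubics of \cite{RS,RS42}, but no connected subgroup of positive dimension acts regularly on any open subset of such a cubic.

Cylinders in $X$ correspond to $\Ga$-actions on the affine cone over $X$, see \cite{KPZ}. For these actions we obtain a complete classification in all dimensions and for all weights.

\begin{thmB}
Let $F\in\C[x_1,\ldots,x_N]$, $N\geq3$, be weighted homogeneous with positive weights, and suppose that the origin is its unique critical point. The hypersurface $\{F=0\}\subset\C^N$ admits a nontrivial $\Ga$-action if and only if the Hessian of $F$ at the origin has rank at least two.
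\end{thmB}

For cones over smooth cubic surfaces this is the theorem of Cheltsov, Park and Won \cite{CPW}, which answered a question of Flenner and Zaidenberg \cite{FZ}. For $F=x_1^{a_1}+\cdots+x_N^{a_N}$ it is the rigidity conjecture for Pham--Brieskorn hypersurfaces stated in \cite{CPPZ}. The case $N=3$ of that conjecture is due to Kaliman and Zaidenberg \cite{KZ}, and the case $N=4$ to Chitayat and Dubouloz \cite{CD}. The arguments of \cite{CPW,CD} rest on the birational geometry of surfaces.

Our method is different. We consider a finite dimensional space $J$ of Laurent polynomial loops in $\{F=0\}$ and the subvariety $\Lambda\subset J$ of loops without poles. Theorem \ref{criterion} says that, modulo $2$ and rational equivalence, $\Lambda$ cannot be moved to an invariant cycle missing the general constant loop. An action of $\Ga$ produces such a motion. So does an action of $\Gm$ on an open subset of a cubic fourfold, when a zero and a pole are made to collide.

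Several ingredients have well known antecedents. Stratifying jets by their order is standard, see for example \cite{Mustata}. The products appearing in Section \ref{parity} are cobordism analogues of the coefficients of Givental's hypergeometric series \cite{Givental}. Formal group laws are a familiar tool for fixed point problems, see \cite{Haution}, and laws of large height play a related role in \cite{AB}. The collision in Section \ref{mult} is modelled on Seidel's invertible elements in quantum cohomology \cite{Seidel}. No result on quantum cohomology is used.

These theorems do not decide whether the very general cubic fourfold is stably rational, nor whether a further Hassett divisor consists of rational cubics. We have not been able to settle either question.

\section{A parity criterion via truncated loops}\label{parity}

Let $V=\C^N$, $N\geq 3$, with coordinates $x_i$ of positive integer weights $w_i$. Let $F$ be weighted homogeneous of degree $d$, with the origin as its unique critical point. The hypersurface $Y=\{F=0\}$ is normal and connected, hence irreducible. We shall need the following condition:
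\begin{equation}\label{star}\tag{$*$}
\begin{gathered}
w_i<d/2\text{ for }i\geq2,\qquad w_1\leq d/2,\\
\text{and if $w_1=d/2$ then $x_1^2$ occurs in }F.
\end{gathered}
\end{equation}
It holds for ordinary forms of degree $d\geq3$.

Fix integers $E\geq0$, $m\geq1$ and $M\geq m+dE$. Let $\cL$ be the vector space of $N$-tuples of Laurent polynomials
$$x_i(s)=\sum_{-w_iE\leq k<M}x_{i,k}\,s^k ,$$
write $F(x(s))=\sum_kF_k\,s^k$, and put
$$J=J(E,m,M)=\{x\in\cL\;:\;F_k=0\text{ for all }k<m\}.$$
The torus $T=\Gm^2$ acts on $\cL$ with weight $(w_i,k)$ on the coordinate $x_{i,k}$. The function $F_k$ has weight $(d,k)$, so $J$ is invariant. We identify $V$ with the space of constant loops. Then $J\cap V=Y$.

Let $\rho\leq E$ be a rational number with $-d\rho<m$. Let $\cL_\rho\subset\cL$ be defined by $x_{i,k}=0$ for $k<-w_i\rho$. Let $V_\rho\subset V$ be spanned by the coordinate axes with $w_i\rho\in\Z$, and let
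$$\ell_\rho:\cL_\rho\to V_\rho,\qquad x\mapsto(x_{i,-w_i\rho})_i$$
be the leading coefficient. We let $T$ act on $V_\rho$ so that $\ell_\rho$ is equivariant, and we set
$$Y_\rho=Y\cap V_\rho,\quad P_\rho=\ell_\rho^{-1}(Y_\rho),\quad J_\rho=J\cap\cL_\rho,\quad J_\rho^\circ=J_\rho\setminus\ker\ell_\rho .$$
We only consider values of $\rho$ with $V_\rho\neq0$. If $\rho'<\rho$ are consecutive such values, then $J_\rho\setminus J^\circ_\rho=J_{\rho'}$.

\begin{lem}\label{strata}
The set $J_\rho$ is the zero locus in $P_\rho$ of the functions $F_k$ with $-d\rho<k<m$. Together with $\ell_\rho$, these functions define a smooth map from $P_\rho\setminus\ker\ell_\rho$ to the product of $Y_\rho\setminus0$ with an affine space. The map $J_\rho^\circ\to Y_\rho\setminus0$ is a composition of equivariant torsors under vector bundles.
\end{lem}

\begin{proof}
Call $k+w_i\rho$ the height of $x_{i,k}$. On $\cL_\rho$ all coordinates have nonnegative height, and each monomial of $F_k$ has total height $k+d\rho$. Hence $F_k$ vanishes on $\cL_\rho$ for $k<-d\rho$. If $d\rho\in\Z$ then $F_{-d\rho}=F\circ\ell_\rho$, and otherwise $F$ vanishes on $V_\rho$. This proves the first assertion. For $-d\rho<k<m$ we have
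$$F_k=\sum_i\frac{\partial F}{\partial x_i}(\ell_\rho(x))\;x_{i,\,k+(d-w_i)\rho}+G_k,$$
where $G_k$ involves only coordinates of height less than $k+d\rho$. The sum runs over the $i$ with $(d-w_i)\rho\in\Z$, and the coordinates occurring in it exist because $M\geq m+dE$. The remaining partial derivatives vanish identically on $V_\rho$. Since $dF\neq0$ away from the origin, the displayed linear form is nonzero whenever $\ell_\rho(x)\neq0$. We conclude by adjoining the coordinates in order of increasing height.
\end{proof}

In particular $J_0^\circ$ is smooth and irreducible of dimension
$$D=NM-m.$$
We denote its closure by $\Lambda$. Both of the main theorems will be deduced from the following statement.

\begin{thm}\label{criterion}
Assume \eqref{star}. Let $S\subset J$ be a closed $T$-invariant subset which does not contain $Y$. Then the class of $\Lambda$ in $\CH_D(J)/2$ is not in the image of $\CH_D(S)/2$.
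\end{thm}

The proof uses the algebraic cobordism $\Omega_*$ of Levine and Morel. We recall from \cite{LM} the properties we need, which hold for possibly singular quasi-projective schemes.
\begin{itemize}
\item There are projective push-forwards, smooth pull-backs, refined pull-backs along regular embeddings, and Chern classes, with the usual compatibilities. The right exact localization sequence, homotopy invariance for torsors under vector bundles, and the projective bundle formula hold.
\item The coefficient ring is the Lazard ring $\LL=\bigoplus_{j\geq0}\LL_j$, which is torsion free. The first Chern class of a tensor product is given by the universal formal group law.
\item $\Omega_j(Z)=0$ for $j<0$. The $\LL$-module $\Omega_*(Z)$ is generated by the classes of resolutions of the irreducible closed subvarieties of $Z$, and $\Omega_*(Z)/\LL_{>0}\Omega_*(Z)=\CH_*(Z)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{criterion}]
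{\it Step 1: notation.} Let $b\geq1$ be an integer, to be chosen in Step 4. Put $\mathcal U=(\C^2\setminus0)\times(\C^{b+1}\setminus0)$ and $B=\mathcal U/T=\p^1\times\p^b$. For an invariant locally closed subset $Z$ of a representation of $T$, write $Z_B=(Z\times\mathcal U)/T$. A line of weight $(w,k)$ gives the bundle $\mathcal O(w,k)$, whose first Chern class we denote by $e(w,k)$. With $h=e(1,0)$ and $u=e(0,1)$ we have
$$R:=\Omega_*(B)=\LL[h,u]/(h^2,u^{b+1}).$$
Let $[k]\in\LL[[u]]$ be the $k$-fold formal sum of $u$. Then $[-k]$ is a unit times $[k]$, and $h^2=0$ gives
\begin{equation}\label{euler}
e(d,0)=d\cdot h,\qquad h\cdot e(w,k)=h\cdot[k].
\end{equation}
The torsor $Z\times\mathcal U\to Z_B$ is obtained from $\mathcal O(-1,0)$ and $\mathcal O(0,-1)$ by removing the zero sections. Hence, up to a shift of degrees,
\begin{equation}\label{forget}
\Omega_*(Z_B)/(h,u)=\Omega_*(Z\times\mathcal U)=\Omega_*(Z).
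\end{equation}
If $C$ is a closed invariant subset of a representation $W$, let $I(C)\subset R$ be the image of $\Omega_*(C_B)\to\Omega_*(W_B)=R$. It is an ideal.

\smallskip
{\it Step 2: three special cases.}
\begin{itemize}
\item[(a)] For $Y\subset V$ we have $I(Y)\subset dh\,R$.
\item[(b)] If $C\subset\cL$ and $C\cap V$ has codimension at least two in $V$, then $I(C)=0$.
\item[(c)] If $w_1=d/2$ and $w_1\rho\in\Z$, then for $Y_\rho\subset V_\rho$ we have $I(Y_\rho)\subset e(w_1,-w_1\rho)\,R$.
\end{itemize}
The second factor of $T$ acts trivially on $V$. So $V_B=V'\times\p^b$, where $V'=\bigoplus\mathcal O(w_i)$ is a bundle of rank $N$ over $\p^1$, and every invariant $C\subset V$ gives $C_B=C'\times\p^b$. We have $\Omega_j(V')=\Omega_{j-N}(\p^1)$. Resolutions of subvarieties of $V'$ of dimension less than $N$ therefore have class zero. A resolution of the divisor $Y'$ has class $dh$ in $\Omega_0(\p^1)=\CH_0(\p^1)$. By the projective bundle formula this proves (a), and it shows that $I(C)=0$ when $C\subset V$ has codimension at least two.

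For $C\subset\cL$, the pull-back along $V_B\subset\cL_B$ is the identity of $R$. By the refined pull-back it carries $I(C)$ into the ideal attached to $C\cap V\subset V$. This gives (b).

In case (c), condition \eqref{star} says that the punctured $x_1$-axis of $V_\rho$ does not meet $Y_\rho$. Hence $I(Y_\rho)$ restricts to zero on the complement of the zero section of $\mathcal O(w_1,-w_1\rho)$. The cobordism ring of that complement is $R/(e(w_1,-w_1\rho))$.

\smallskip
{\it Step 3: the ideal of $J$.} For each of the finitely many $\rho\in[0,E]$ with $V_\rho\neq0$, define
$$\tau_\rho=\kappa_\rho\cdot\prod_{i}\ \prod_{w_i\rho<k\leq w_iE}[k]\ \cdot\prod_{0<k<d\rho}[k]\ \cdot\prod_{0<k<m}[k]\ \in\LL[[u]].$$
Here $\kappa_\rho=[w_1\rho]$ if $\rho>0$, $w_1=d/2$ and $w_1\rho\in\Z$, and $\kappa_\rho=1$ otherwise. We claim that
\begin{equation}\label{ideal}
I(J)\subset\sum_\rho dh\,\tau_\rho\,R .
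\end{equation}

Let $\alpha\in\Omega_*((J_\rho)_B)$. By Lemma \ref{strata}, homotopy invariance and localization, there is a class $\beta\in\Omega_*((Y_\rho)_B)$ whose pull-back agrees with $\alpha$ over $J_\rho^\circ$. Pull $\beta$ back to the vector bundle $(P_\rho)_B$. Then take the refined pull-back to the zero locus of the section $(F_k)$ of $\bigoplus_{-d\rho<k<m}\mathcal O(d,k)$. This gives a class $\alpha'\in\Omega_*((J_\rho)_B)$. By the smoothness assertion of Lemma \ref{strata}, $\alpha'$ also agrees with $\alpha$ over $J_\rho^\circ$. Thus $\alpha-\alpha'$ comes from $J_\rho\setminus J^\circ_\rho$.

If $\bar\beta\in I(Y_\rho)$ is the image of $\beta$, then the image of $\alpha'$ in $\Omega_*(\cL_B)=R$ is
$$\bar\beta\cdot\prod_i\ \prod_{w_i\rho<k\leq w_iE}e(w_i,-k)\ \cdot\prod_{-d\rho<k<m}e(d,k).$$
If $\rho>0$, the last product contains $e(d,0)=dh$, and \eqref{euler} and (c) show that this element lies in $dh\,\tau_\rho R$. If $\rho=0$, the same follows from \eqref{euler} and (a).

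Starting from $J=J_E$ and descending through the values of $\rho$, we are left with a class on $J_0\setminus J_0^\circ$. This set meets $V$ only at the origin, so it contributes zero by (b). This proves \eqref{ideal}.

\smallskip
{\it Step 4: a formal group law of large height.} Let $Q$ be a power of $2$. Consider the Honda law over $\mathbb F_2$, that is, the reduction of the law with logarithm $\sum_{j\geq0}u^{Q^j}/2^j$, see \cite{Honda}. It satisfies $[2]=u^Q$ and agrees with the additive law in degrees less than $Q$. The corresponding homomorphism $\LL\to\mathbb F_2$ therefore kills $\LL_j$ for $0<j<Q-1$. It sends $[k]$ to a series of order $Q^{v(k)}$, where $v$ is the $2$-adic valuation. In $\mathbb F_2[[u]]$ we get
\begin{equation}\label{orders}
\ord\tau_\rho-\ord\tau_0=\ord\kappa_\rho+\sum_{0<k<d\rho}Q^{v(k)}-\sum_i\ \sum_{0<k\leq w_i\rho}Q^{v(k)} .
\end{equation}

Let $\rho>0$. Since $V_\rho\neq0$, some $w_i\rho$ is a positive integer, so $d\rho\geq2$. Choose $n\geq0$ with $2^n<d\rho\leq2^{n+1}$. The right hand side of \eqref{orders} is a polynomial in $Q$ of degree at most $n$, and the first sum contains $Q^n$ exactly once. In the last sum $k\leq w_i\rho\leq d\rho/2\leq2^n$. By \eqref{star}, the term $Q^n$ can occur there only for $i=1$, with $w_1=d/2$ and $w_1\rho=2^n$. In that case it is cancelled by $\ord\kappa_\rho$.

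Hence the polynomial has positive leading coefficient. We fix $Q\geq D+2$ so large that $\ord\tau_\rho\geq\ord\tau_0$ for all $\rho$, and then we fix $b\geq\max(1,\ord\tau_0)$.

\smallskip
{\it Step 5: conclusion.} Suppose that $[\Lambda]$ comes from $\CH_D(S)/2$. We may enlarge $S$ so that it contains $J_0\setminus J_0^\circ$. The set $S\cap V$ is still a proper closed subset of $Y$, so $I(S)=0$ by (b).

Let $\alpha_0\in\Omega_*(J_B)$ be the refined class of the zero locus of $F_0,\ldots,F_{m-1}$ in $(\cL_0)_B$. Its image in $R$ is a unit times $dh\,\tau_0$. Under \eqref{forget}, its image in $\CH_D(J)$ is $[\Lambda]$ plus a class coming from $S$. Hence there is $\alpha_S\in\Omega_*(S_B)$, of the same degree, such that $\alpha_0-\alpha_S$ has image zero in $\CH_D(J)/2$. By \eqref{forget},
$$\alpha_0-\alpha_S\in(2,h,u,\LL_1,\ldots,\LL_D)\cdot\Omega_*(J_B).$$
We push this relation forward to $R$ and apply \eqref{ideal}. Since $h^2=0$ and $\LL$ is torsion free, we may take the coefficient of $h$ and divide it by $d$. We obtain
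$$\tau_0\in(2,u,\LL_1,\ldots,\LL_D)\cdot(\tau_\rho)_\rho\qquad\text{in }\LL[u]/(u^{b+1}).$$
Applying $\LL\to\mathbb F_2$ gives $\tau_0\in(u\tau_0,\,u^{b+1})$ in $\mathbb F_2[[u]]$. This contradicts $\ord\tau_0\leq b$.
\end{proof}

\section{Rigidity of weighted homogeneous hypersurfaces via loops with one pole}\label{add}

The loops in $J$ satisfy the equation of $Y$ only approximately. In order to move them, we extend an action to the ambient space with second order accuracy. For a polynomial $a$, let $V_a$ and $Y_a$ denote the open sets where $a\neq0$.

\begin{lem}\label{lift}
Let $a$ be weighted homogeneous of positive degree and not divisible by $F$. Suppose that $G=\Ga$ or $G=\Gm$ acts on $Y_a$ leaving $a$ invariant. Then the action extends to a morphism $\psi:G\times V_a\to V$ such that $\psi(1_G,x)=x$ and
$$F(\psi(t,x))\equiv F(x)\pmod{F(x)^2}.$$
\end{lem}

\begin{proof}
Extend the action to any morphism $\varphi:G\times V_a\to V$. Subtracting $\varphi(1_G,x)-x$, which is divisible by $F$, we arrange that $\varphi(1_G,x)=x$. By the Nullstellensatz, $a^l=\sum_i\theta_i\,\partial F/\partial x_i$ for some $l$ and some polynomial vector $\theta$. Put
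$$\psi=\varphi-a^{-l}\,\big(F(\varphi)-F\big)\,\theta(\varphi).$$
Both $F(\varphi)-F$ and $a(\varphi)-a$ are divisible by $F$, so the congruence follows from Taylor's formula.
\end{proof}

\begin{thm}\label{rigid}
With the notation of Section \ref{parity}, the hypersurface $Y$ admits a nontrivial $\Ga$-action if and only if the quadratic part $q$ of $F$ has rank at least two.
\end{thm}

\begin{proof}
Suppose that $q$ has rank at least two. Either $q$ involves a variable $y$ of weight greater than $d/2$, or all its variables have weight $d/2$. In the second case a linear change of these variables produces a variable $y$ which occurs in $q$ while $y^2$ does not. In both cases $F=yA+A'$, where $A$ and $A'$ do not involve $y$ and $A$ has nonzero linear part. Being weighted homogeneous, $A$ can be taken as a coordinate $x$. If $z$ is a third coordinate, the derivation $x\,\partial_z-(\partial_zA')\,\partial_y$ is locally nilpotent, kills $F$, and is nonzero on $Y$.

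Suppose now that $q$ has rank at most one. After a linear change of the variables of weight $d/2$, we have $q=0$ or $q=x_1^2$. Since $dF$ does not vanish along the $x_i$-axis, $F$ contains a monomial $x_i^kx_j$ with $k\geq1$. If $w_i\geq d/2$ then $k=1$, so that $x_i$ occurs in $q$. Hence \eqref{star} holds.

Assume that $\C[Y]$ has a nonzero locally nilpotent derivation $\partial$. Replacing it by its component of highest degree, we may take $\partial$ homogeneous. Its kernel is then a graded subring of transcendence degree $N-2$, algebraically closed in $\C[Y]$; see \cite{Freudenburg} for these facts. Choose algebraically independent homogeneous elements $g_1,\ldots,g_{N-2}$ of the kernel, and a homogeneous $r$ with $a:=\partial r\neq0$ and $\partial a=0$. Multiplying $r$ by $g_1$, we may assume that $a$ has positive degree. We lift all of them to weighted homogeneous polynomials.

The $g_j$ and $r$ form a transcendence basis of $\C(Y)$. So we can fix $\delta\in Y_a$ at which $dF,dg_1,\ldots,dg_{N-2},dr$ are linearly independent. Let $\psi$ be given by Lemma \ref{lift}. Modulo $F$ we have
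$$g_j(\psi)\equiv g_j,\qquad r(\psi)\equiv r+ta .$$
Let $E$ bound the degree in $t$ of the coordinates of $\psi$. Choose $m$ greater than the degrees in $t$ of $F(\psi)$, $g_j(\psi)$ and $r(\psi)$. Finally take $M\geq m+E\max(d,\deg g_j,\deg r)$, where degrees are weighted. Consider the invariant closed subscheme
$$Z=\{x\in J\;:\;g_j(x(s))\in\C[s]\text{ for all }j,\quad s\cdot r(x(s))\in\C[s]\}$$
of $J=J(E,m,M)$. It contains $\Lambda$. Let $c$ be the function on $Z$ given by the coefficient of $s^{-1}$ in $r(x(s))$. We claim that $Z$ is smooth of dimension $D+1$ at $\delta$, and that $dc\neq0$ there.

If $v(s)$ is tangent to $Z$ at $\delta$, then $d_\delta F(v)\equiv0\bmod s^m$, the $d_\delta g_j(v)$ have no pole, and $d_\delta r(v)$ has at most a simple pole. By the choice of $\delta$, the polar part of $v$ is determined by $dc(v)$. If $dc(v)=0$, then $v$ is tangent to $J_0^\circ$. Thus $\dim T_\delta Z\leq D+1$.

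Conversely, let $y\in J_0^\circ$ with $a(y(0))\neq0$, and let $\zeta\in\C$. The vector of Laurent series $x=\psi(\zeta/s,\,y(s))$ has poles of order at most $E$. Since $F(y)\in s^m\C[s]$, Lemma \ref{lift} and the choice of $m$ give
$$F(x)\in s^m\C[[s]],\qquad g_j(x)\in\C[[s]],\qquad r(x)\in\frac{\zeta\,a(y(0))}{s}+\C[[s]].$$
Truncating $x$ modulo $s^M$ changes these three series by multiples of $s^m$. We obtain a morphism from a neighbourhood of $(0,\delta)$ in $\A^1\times J_0^\circ$ to $Z$. It is the inclusion for $\zeta=0$, and it pulls $c$ back to $\zeta\,a(y(0))$. Its differential at $(0,\delta)$ is therefore injective. Hence $\dim_\delta Z\geq D+1$, and the claim follows.

Let $W$ be the irreducible component of $Z$ through $\delta$. It is invariant because $T$ is connected, and $c$ is semi-invariant. The principal divisor of $c$ on $W$ is $[\Lambda]$ plus a cycle supported on a closed invariant set which misses $\delta$. This contradicts Theorem \ref{criterion}.
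\end{proof}

\begin{rmk}\label{cylinder}
Let $X\subset\p^{N-1}$ be a smooth hypersurface of dimension at least three, with affine cone $Y$. Let $U\simeq Z\times G$ be an open subset, where $G=\Ga$ or $\Gm$. Since $\operatorname{Pic}U=\operatorname{Pic}Z$, we may shrink $Z$ so that $U$ is affine and $\mathcal O_U(1)$ is trivial. The complement of $U$ is then a divisor, and by the Lefschetz theorem it is the zero set of a form $a$ of positive degree. Thus
$$Y_a\simeq Z\times G\times\Gm ,$$
where the last factor corresponds to the scalar action.

If $G=\Ga$, its infinitesimal generator $\partial$ kills the unit $a$. For large $l$ the derivation $a^l\partial$ preserves $\C[Y]$ and is locally nilpotent. This is the argument of \cite{KPZ}. By Theorem \ref{rigid}, $X$ contains no cylinder if its degree is at least three.
\end{rmk}

\section{Open subsets of cubic fourfolds via loops with two poles}\label{mult}

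Let $X=\{F=0\}\subset\p^5$ be a smooth cubic, with hyperplane class $H$. Now $N=6$, $d=3$, and all the weights are equal to one.

\begin{thm}\label{fourfold}
No nonempty open subset of $X$ is isomorphic to $Z\times\A^1$ or to $Z\times\Gm$. Every regular action of a connected linear algebraic group on an open subset of $X$ is trivial.
\end{thm}

\begin{proof}
A connected linear algebraic group is generated by copies of $\Ga$ and $\Gm$. A variety with a nontrivial action of one of these has an open subset of the form $Z\times\A^1$ or $Z\times\Gm$, by Rosenlicht's cross section theorem \cite{Rosenlicht}. So the first assertion implies the second. By Remark \ref{cylinder} it remains to exclude $Z\times\Gm$.

\smallskip
{\it Step 1: cycles on $J$ modulo $2$.} We have
$$\CH^i(Y\setminus0)=\CH^i(X)/H\cdot\CH^{i-1}(X).$$
This group vanishes for $i=1$ and for $i\geq4$, because $\operatorname{Pic}X=\Z H$, $\CH^4(X)=\Z$, and $X$ contains a line. The group $\CH^3(X)$ is generated by lines, see \cite{Shen}. Any two lines are algebraically equivalent, and algebraically trivial cycles form a divisible group. So $\CH^3(X)/2\simeq\Z/2$, and it is generated by the class $H^3$ of odd degree. Hence $\CH^i(Y\setminus0)/2=0$ unless $i=0$ or $i=2$.

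Let $J=J(E,m,M)$ with $m$ divisible by $3$. It is the disjoint union of the strata $J_\rho^\circ$, for the integers $-m/3<\rho\leq E$, and of an affine space of dimension $D-m$. By Lemma \ref{strata}, $J_\rho^\circ$ has dimension $D+3\rho$ and has the same Chow groups, graded by codimension, as $Y\setminus0$. By localization we obtain:
\begin{itemize}
\item[(i)] $\CH_{D+j}(J)/2=0$ if $j\equiv-1\pmod3$;
\item[(ii)] for $0\leq\rho\leq E$, the group $\CH_{D+3\rho}(J)/2$ is generated by the closure of $J^\circ_\rho$.
\end{itemize}

\smallskip
{\it Step 2: the action on the cone.} Suppose that $Z\times\Gm$ is open in $X$. By Remark \ref{cylinder} we may assume that $\C[Y_a]=\C[Z][\mu^{\pm1},\lambda^{\pm1}]$, where $\C[Z]$ and $\mu$ have degree zero and $\lambda$ has degree one. The unit $a$ is a nonconstant monomial in $\mu,\lambda$ times a unit of $\C[Z]$. The identity component of its stabilizer in $\Gm^2$ is a copy of $\Gm$. This group acts effectively on $Y_a$, commutes with the scalars, and fixes $a$.

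Multiplying by powers of $a$, we find invariant forms $g_1=a,g_2,g_3,g_4$ and a form $r$ of weight one for this action, which together are algebraically independent on $Y$. Fix $\delta\in Y_a$ with $r(\delta)\neq0$ at which $dF,dg_1,\ldots,dg_4,dr$ are linearly independent. Let $\psi$ be given by Lemma \ref{lift}. Modulo $F$ we have
$$g_j(\psi)\equiv g_j,\qquad r(\psi)\equiv t\,r .$$
Let $E$ bound the absolute values of the exponents of $t$ in $\psi$. Let $m$ be a multiple of $3$ exceeding the absolute values of the exponents of $t$ in $F(\psi)$, $g_j(\psi)$ and $r(\psi)$. Take $M\geq m+E\max(3,\deg g_j,\deg r)$, and put $J=J(E,m,M)$.

\smallskip
{\it Step 3: two colliding poles.} For $z\in\A^1$ put $p=s(s-z)$. Let $\mathcal J\to\A^1$ be the scheme of pairs $(z,x)$ such that
$$x=P/p^E,\qquad P\in\C[s]^6,\quad\deg P<2(E+M),\qquad F(x)\in p^m\C[s].$$
The fibre over $z=0$ is $J'=J(2E,2m,2M)$. We write $\Lambda'\subset J'$ for the subvariety of Section \ref{parity}, which has dimension $2D$. Taking the Laurent expansions of $x$ at $s=0$ and $s=1$, truncated at order $M$, identifies the fibre over $z=1$ with $J\times J$, by the Chinese remainder theorem. The action of $T$ on $J'$ extends to $\mathcal J$, the second factor rescaling $s$ and $z$ together. It identifies $\mathcal J|_{z\neq0}$ with $J\times J\times\Gm$.

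Let $\mathcal Z\subset\mathcal J$ be defined by
$$g_j(x)\in\C[s]\text{ for all }j,\qquad\frac{s}{s-z}\,r(x)\in\C[s].$$
These conditions express divisibility by monic polynomials, so they define an invariant closed subscheme. Its fibre over $z=1$ is $Z_-\times Z_+$, where
$$Z_\pm=\{x\in J\;:\;g_j(x)\in\C[s]\text{ for all }j,\quad r(x)\in s^{\pm1}\C[s]\}.$$
We claim that $\mathcal Z$ is smooth of dimension $2D+1$ at $(0,\delta)$, and that $dz\neq0$ there.

A tangent vector at this point is given by $z=\epsilon\zeta$ and $x=\delta+\epsilon v(s)$, with $\epsilon^2=0$. It satisfies $d_\delta F(v)\equiv0\bmod s^{2m}$, and neither the $d_\delta g_j(v)$ nor $d_\delta r(v)+\zeta r(\delta)/s$ have a pole. If $\zeta=0$, then $v$ has no pole and is tangent to $\Lambda'$. The tangent space therefore has dimension at most $2D+1$.

Conversely, let $\mathcal J^0\subset\mathcal J$ consist of the pairs $(z,y)$ in which $y$ is a polynomial vector. It is defined by $2m$ equations in $\A^{12M+1}$. By Lemma \ref{strata} it is smooth over $\A^1$ at $(0,\delta)$, of relative dimension $2D$. Near this point $a(y)$ is invertible modulo every power of $p$, so we can form
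$$x=\psi\Big(\frac{s-z}{s},\,y\Big)$$
in the $p$-adic completion of the ring of polynomials in $s$, with $p$ inverted. The function $t=(s-z)/s$ and its inverse both lie in $p^{-1}\C[z,s]$, and $p^m$ divides $F(y)$. By Lemma \ref{lift} and the choices of $E$ and $m$, the elements
$$p^Ex,\qquad p^{-m}F(x),\qquad g_j(x),\qquad t^{-1}r(x)$$
all lie in the completion itself. By the choice of $M$, this remains true when $p^Ex$ is replaced by its remainder modulo $p^{E+M}$.

We obtain a morphism over $\A^1$ from a neighbourhood of $(0,\delta)$ in $\mathcal J^0$ to $\mathcal Z$. For $z=0$ we have $t=1$, and the morphism is the inclusion. Its differential at $(0,\delta)$ is therefore injective, which proves the claim.

Let $W$ be the irreducible component of $\mathcal Z$ through $(0,\delta)$. It is invariant, and the divisor of $z$ on $W$ is
\begin{equation}\label{special}
[W_0]=[\Lambda']+(\text{a cycle on a closed invariant subset of $J'$ missing }\delta).
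\end{equation}
The fibre $W_1$ is an irreducible component of $Z_-\times Z_+$. So $W_1=\Gamma_-\times\Gamma_+$ for irreducible components $\Gamma_\pm$ of $Z_\pm$. These are $T$-invariant, and $\dim\Gamma_\pm=D\pm j$ for some $j\in\Z$.

\smallskip
{\it Step 4: one of the classes $[\Gamma_\pm]$ vanishes in $\CH_*(J)/2$.} If $j$ is not divisible by $3$, this follows from (i).

Suppose that $|j|=3\rho$. Let $\Gamma$ be the factor of dimension $D+3\rho$, and take $\Gamma=\Gamma_+$ if $\rho=0$. We have $\rho\leq E$, since $\dim J=D+3E$. The loop $s^{-\rho}\delta$ does not belong to $\Gamma$. Indeed, for $\rho>0$ the function $g_1(s^{-\rho}\delta)$ has a pole, and for $\rho=0$ we have $r(\delta)\notin s\,\C[s]$.

Multiplication by $s^\rho$ identifies $J$ with $J(E-\rho,m+3\rho,M+\rho)$, equivariantly up to an automorphism of $T$. It carries the closure of $J_\rho^\circ$ to the subvariety $\Lambda$ of the new space, and it carries $\Gamma$ to a closed invariant set missing $\delta$. If $[\Gamma]$ were nonzero modulo $2$, it would be equal to $[\Lambda]$ by (ii). Theorem \ref{criterion} excludes this.

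\smallskip
{\it Step 5: conclusion.} By Step 4, $[W_1]=[\Gamma_-]\times[\Gamma_+]$ is zero in $\CH_*(J\times J)/2$. So the class of $W|_{z\neq0}\simeq W_1\times\Gm$ is zero in $\CH_*(\mathcal J|_{z\neq0})/2$. The specialization homomorphism \cite[\S20.3]{Fulton} gives $[W_0]=0$ in $\CH_{2D}(J')/2$. In view of \eqref{special}, this contradicts Theorem \ref{criterion} for $J'$.
\end{proof}

\begin{rmk}
The algebraic surfaces on $X$, which govern its rationality, contribute to $\CH_*(J)/2$ only in dimensions congruent to $D-2$ modulo $3$. The dimensions of $\Gamma_-$ and $\Gamma_+$ add up to $2D$, so they cannot both be of this form. For this reason Theorem \ref{fourfold} holds in every Hassett divisor.
\end{rmk}

\section{The parity criterion from a numerical point of view}

For a cubic fourfold, formula \eqref{orders} gives the values in Table \ref{tab}. The leading term comes from a power of $2$ lying strictly between $\rho$ and $3\rho$. For $Q=2$, the height of the multiplicative law, all the listed values are negative. This explains why the proof needs formal group laws of large height.

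\begin{table}[htbp]
\centering
\begin{tabular}{cl}
\hline
$\rho$ & $\ord\tau_\rho-\ord\tau_0$\\
\hline\hline
$1$ & $Q-5$\\
$2$ & $Q^2-5Q-3$\\
$3$ & $Q^3+Q^2-4Q-8$\\
$4$ & $Q^3-5Q^2-3Q-6$\\
\hline
\end{tabular}
\medskip
\caption{Orders of the classes attached to loops with a pole of order $\rho$ on the cone over a cubic fourfold.}
\label{tab}
\end{table}

No power of $2$ lies strictly between $\rho$ and $2\rho$ when $\rho$ is itself a power of $2$, so the estimate fails for quadrics. Take for instance $F=x_1^2+x_2x_3$ and $\rho=1$. The right hand side of \eqref{orders} is $1+1-3=-1$ for every $Q$. Then $\tau_0$ is a unit times $u\,\tau_1$, and Step 5 of the proof of Theorem \ref{criterion} yields no contradiction. This is as it must be, since this surface carries a nontrivial action of $\Ga$.

\end{document}
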